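\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{A Gaussian representation for the increments of Markov local times, and their exact moduli of continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\{L^x_t\}$ be the local times of a Markov process with potential density $u(x,y)$. No symmetry is assumed. Let $B_s(x)$ be the Gaussian process with covariance $(s\wedge s')(u(x,y)+u(y,x))$, and let $d$ be the natural metric of $G=B_{1/2}$. On a compact set where $d$ is doubling we construct $L$ and $B$ together so that
\[
L^x_t-L^y_t=B_{L^x_t}(x)-B_{L^x_t}(y)+O\big(d(x,y)^{3/2-\epsilon}\big)
\]
almost surely, uniformly in $x$, $y$ and bounded $t$. The exponent $3/2$ is best possible. Assuming only that $G$ is continuous, we show that every exact local or uniform modulus of continuity of $G$ is an exact modulus for the local times, with the factor $(2L^x_t)^{1/2}$, for all $t$ simultaneously.
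\end{abstract}

\section{Introduction}

In \cite{CLMR} Chen, Li, Marcus and Rosen find the fluctuations, when $p=2$ and the integral is over the whole line, in the following law for Brownian local time \cite{lp}:
\begin{equation}\label{1.1}
\lim_{h\downarrow0}\int_a^b\Big|\frac{L^{x+h}_t-L^x_t}{\sqrt{2h}}\Big|^p\,dx=E|\eta|^p\int_a^b(2L^x_t)^{p/2}\,dx\qquad\text{a.s.}
\end{equation}
(Here $\eta=N(0,1)$.) Behind (\ref{1.1}) is a general principle: near a point $x$, the increments of local time should be those of a Gaussian process, with variance proportional to $L^x_t$. For symmetric Markov processes many instances of this principle have been deduced from isomorphism theorems; see \cite{book}. The Gaussian isomorphism theorems require symmetry. In this paper we prove the principle itself, path by path and without symmetry.

Let $X$ be a Borel right process, with any initial law, on a locally compact separable metric space $(S,\rho)$. Suppose that $X$ has a local time $L^x_t$ at each point $x$. Let $T_x$ be the hitting time of $x$ and $\tau_x(s)=\inf\{t:L^x_t>s\}$. We consider two cases.
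\begin{itemize}
\item[(R)] $P^x(T_y<\infty)=1$ for all $x,y$, and for some point $o$ we have $E^oL^x_{\tau_o(1)}=1$ for all $x$. We set $u(x,y)=E^xL^y_{T_o}$.
\item[(T)] $u(x,y):=E^xL^y_\infty<\infty$, and there are measures $\pi_n$ such that $\int u(x,y)\,\pi_n(dx)\to1$ for every $y$.
\end{itemize}
In each case the second requirement is a normalization. In (T) it can be arranged whenever some initial law $\pi$ gives each point a positive chance of being hit: divide $L^y$ by $\int u(x,y)\,\pi(dx)$. Killing at an independent exponential time always makes $E^xL^y_\infty$ finite. After such killing, (T) holds with the usual normalization for L\'evy processes and for strongly symmetric processes.

The kernel $u(x,y)+u(y,x)$ is positive definite; see \cite{EK1} or Lemma \ref{lem-trace}. Let $G$ and $B$ be mean zero Gaussian processes with
\[
EG_xG_y=\tfrac12\big(u(x,y)+u(y,x)\big),\qquad EB_s(x)B_{s'}(y)=2(s\wedge s')\,EG_xG_y,
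\]
and let $d^2(x,y)=E(G_x-G_y)^2$. {\it We assume throughout that $G$ has continuous paths.} The local times then have a jointly continuous version, which we always use; see \cite{EK1,perm} and Lemma \ref{lem-cont}.

\begin{theorem}\label{theo-coup}
Let $K\subseteq S$ be compact and let $0\le\gamma\le\alpha$. Suppose that for $0<r\le R\le\diam_dK$, a closed $d$-ball of radius $R$ in $K$ contains at most
\begin{equation}\label{pack}
C_0R^{-\gamma}(R/r)^\alpha
\end{equation}
points at mutual distances at least $r$. Then $X$ and $B$ can be defined on one probability space so that, almost surely, for all $t_0<\infty$ and all $\beta<\beta_0:=1+1/(2+\gamma)$,
\begin{equation}\label{coup}
\sup_{t\le t_0}\ \sup_{x,y\in K,\ x\ne y}\frac{\big|L^x_t-L^y_t-\big(B_{L^x_t}(x)-B_{L^x_t}(y)\big)\big|}{d(x,y)^\beta}<\infty .
\end{equation}
\end{theorem}

Every set of finite upper box dimension for $d$ satisfies (\ref{pack}), with $\gamma=\alpha$. The case $\gamma=0$ is the doubling condition. It gives $\beta_0=3/2$, and we show in Section \ref{sec-coup} that no coupling achieves an exponent larger than $3/2$.

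For example, let $X$ be strictly stable with index $1+2H\in(1,2]$ and any skewness. Then (R) holds with $o=0$, $G$ is a multiple of fractional Brownian motion of index $H$, and $B$ is a fractional Brownian sheet. Theorem \ref{theo-coup} gives, almost surely and uniformly for bounded $s$,
\begin{equation}\label{stable}
L^x_{\tau_0(s)}=s+B_s(x)+O(|x|^{3H/2-\epsilon})\qquad\text{as }x\to0.
\end{equation}
Thus local laws for fractional Brownian motion, such as Chung's law \cite{MoR}, pass at once to $L^{\,\cdot}_{\tau_0(s)}$.

For moduli of continuity we need no hypothesis beyond the continuity of $G$.

\begin{theorem}\label{theo-mod}
Let $w:S\times S\to[0,\infty)$ be any function such that $w(x,y)d(x,y)\to0$ as $x,y\to z$, for each $z\in S$. There is a nonrandom function $\kappa:S\to[0,\infty]$ such that, almost surely,
\begin{equation}\label{kappa}
\limsup_{x,y\to z}\,w(x,y)|G_x-G_y|=\kappa(z)\qquad\text{for all }z.
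\end{equation}
Moreover, almost surely,
\begin{equation}\label{mod}
\limsup_{x,y\to z}\,w(x,y)|L^x_t-L^y_t|=\kappa(z)(2L^z_t)^{1/2}
\end{equation}
for all $z\in S$ and all $t\ge0$ for which the right-hand side is not $\infty\cdot0$.
\end{theorem}

Taking $w(x,y)=1_{\{x\ne y=z\}}/\phi(x)$ we get the local modulus. If $\limsup_{x\to z}|G_x-G_z|/\phi(x)=1$ almost surely, then
\begin{equation}\label{local}
\limsup_{x\to z}\frac{|L^x_t-L^z_t|}{\phi(x)}=(2L^z_t)^{1/2}\qquad\text{for all $t$, a.s.}
\end{equation}
Taking $w(x,y)=1_{\{x,y\in K,\,x\neq y\}}/\phi(x,y)$ we get the uniform modulus. If $\phi$ is an exact uniform modulus for $G$, with constant one, on every nonempty relatively open subset of the compact set $K$, then
\begin{equation}\label{unif}
\lim_{\delta\to0}\ \sup_{\substack{x,y\in K\\0<\rho(x,y)<\delta}}\frac{|L^x_t-L^y_t|}{\phi(x,y)}=\sup_{z\in K}(2L^z_t)^{1/2}\qquad\text{for all $t$, a.s.}
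\end{equation}
In both cases the condition $wd\to0$ is automatic, since otherwise the Gaussian upper limit would exceed $2$ with positive probability.

Theorem \ref{theo-coup} also gives (\ref{1.1}) without symmetry.

\begin{theorem}\label{theo-lp}
Let $S=\R$ and $d(x,y)=\sigma(|x-y|)$, where $\sigma(h)=O(h^c)$ at zero for some $c>0$. Suppose that for each $p\ge1$ and $a<b$,
\begin{equation}\label{glp}
\lim_{h\downarrow0}\int_a^b\Big|\frac{G_{x+h}-G_x}{\sigma(h)}\Big|^p\,dx=(b-a)E|\eta|^p\qquad\text{a.s.}
\end{equation}
Then for each $p\geq1$ and $a<b$, almost surely, for all $t$,
\[
\lim_{h\downarrow0}\int_a^b\Big|\frac{L^{x+h}_t-L^x_t}{\sigma(h)}\Big|^p\,dx=E|\eta|^p\int_a^b(2L^x_t)^{p/2}\,dx .
\]
\end{theorem}

By \cite{lp}, (\ref{glp}) holds for fractional Brownian motion with $H\le1/2$. Theorem \ref{theo-lp} therefore covers all the stable processes above.

\medskip
We compare these results with earlier ones. Convergence in law of rescaled local time increments to a Gaussian sheet is due to Yor \cite{Yor} for Brownian motion and to Rosen \cite{Rosen} for symmetric stable processes. A strong approximation of Brownian local time for large $t$ is given in \cite{CCFR}. For Brownian motion the sheet in (\ref{coup}) can be obtained from Tanaka's formula, as the white noise in \cite{AHS}. That construction uses the continuity of the paths. As far as we know, Theorem \ref{theo-coup} is new even for symmetric stable processes. Its error term is too large for it to yield second order results like the central limit theorem of \cite{CLMR}.

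Exact moduli go back to Ray \cite{Ray} for Brownian motion. Barlow \cite{Barlow} found the exact uniform modulus for L\'evy processes under a regular variation hypothesis. Marcus and Rosen transferred exact moduli from $G$ to $L$ for strongly symmetric processes, for almost every $t$; see \cite[Chapter 9]{book}. In the nonsymmetric case $G$ was introduced by Eisenbaum and Kaspi \cite{EK1}, as the limit in a central limit theorem. Their isomorphism theorem \cite{EK2} involves permanental processes in place of Gaussian ones. It is used in \cite{perm} to get general upper bounds for the moduli, with constants that are not sharp. Exact moduli, for almost every $t$, have recently been found for nonsymmetric processes built from symmetric ones by rebirth \cite{FMR,FR1,FR2}.

\medskip
In Section \ref{sec-chain} we reduce our problems to estimates for finite Markov chains. These estimates must not depend on the number of states. In Section \ref{sec-coup} we derive Theorem \ref{theo-coup} from Lemma \ref{lem-coup}. Section \ref{sec-est} contains the bounds on potentials that we need, and Lemma \ref{lem-coup} is proved in Section \ref{sec-emb}. In Section \ref{sec-mod} we derive Theorem \ref{theo-mod} from Lemma \ref{lem-max}, which is proved in Section \ref{sec-max}. Theorem \ref{theo-lp} is proved in Section \ref{sec-lp}.

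Up to a small error, a difference of local times is a martingale with jumps. We have two ways of removing the jumps. For Theorem \ref{theo-coup} we add an auxiliary Gaussian field, smoother than $G$, that evolves so as to cancel every jump. This is an intertwining in the sense of Rogers and Pitman \cite{RP}. (A different martingale embedding for high dimensional Gaussian approximation appears in \cite{EMZ}.) Running the noise at each state on the clock of that state is an idea from \cite{Kurtz,AHS}. For Theorem \ref{theo-mod} we use Lindeberg's method with a smoothed maximum, as in \cite{Chat,CCK}. We smooth on all scales at once, along the partitions in Talagrand's majorizing measure theorem.

\section{Reduction to finite Markov chains}\label{sec-chain}

We call an irreducible continuous time Markov chain $Y$ on a finite set $F$ {\it balanced} if the columns of its generator $Q=(q_{xy})$ sum to zero. Counting measure is then invariant, and the transpose $Q^*$ generates another balanced chain, the dual. Let $\ell^x_t$ be the time that $Y$ spends at $x$ up to time $t$. We use the notation $T_x$ and $\tau_x(s)$ for $Y$ as well. An edge is a pair $e=(e^-,e^+)$ of distinct states. We write $q_e$ for its rate, $n_e(t)$ for the number of jumps along it up to time $t$, and $\nabla_ef=f(e^+)-f(e^-)$.

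A {\it charge} is a vector $\mu\in\R^F$ whose entries sum to zero. Let $\mu(f)=\sum_x\mu_xf(x)$, and let $f_\mu$ solve $-Qf_\mu=\mu$. It is unique up to an additive constant. Since the chain is balanced,
\begin{equation}\label{norm}
\|\mu\|^2:=\mu(f_\mu)=\frac12\sum_eq_e(\nabla_ef_\mu)^2 .
\end{equation}
When $\mu=\delta_x-\delta_y$ we write $f_{xy}$ for $f_\mu$ and $d(x,y)$ for $\|\mu\|$. The process
\begin{equation}\label{mart}
M_t(\mu):=\mu(\ell_t)+f_\mu(Y_t)-f_\mu(Y_0)=\sum_e\nabla_ef_\mu\,\big(n_e(t)-q_e\ell^{e^-}_t\big)
\end{equation}
is a martingale. By optional stopping,
\begin{equation}\label{hit}
E^x\ell^x_{T_y}=d^2(x,y),\qquad P^z(T_x<T_y)=\frac{f_{xy}(z)-f_{xy}(y)}{d^2(x,y)} .
\end{equation}

Given independent Brownian motions $\xi_e$, and $v\in\R_+^F$, set
\begin{equation}\label{W}
W_v(\mu)=\sum_e\sqrt{q_e}\,\nabla_ef_\mu\ \xi_e(v_{e^-}).
\end{equation}
We write $W_s$ when $v$ is the constant $s$. By (\ref{norm}), $EW_s(\mu)^2=2s\|\mu\|^2$.

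\begin{lemma}\label{lem-trace}
The kernel $u(x,y)+u(y,x)$ is positive definite. Let $F\subseteq S$ be finite, $|F|\geq 2$, and let $A_t=\sum_{x\in F}L^x_t$. On an enlarged probability space there is a balanced chain on $F$ such that $L^x_t=\ell^x_{A_t}$ for all $x\in F$ and $t\geq0$, and $\|\mu\|^2=E\mu(G)^2$ for all charges $\mu$.
\end{lemma}

In particular our two uses of $d$ agree, and $\{W_s(\mu)\}$ has the law of $\{\mu(B_s)\}$.

\begin{proof}
Time changing $X$ by the inverse of $A$ gives a right process on $F$, \cite[Section 65]{Sharpe}. It is a Markov chain, possibly killed, and its occupation times are the local times of $X$.

In case (R) this chain is irreducible and is not killed. Suppose that $o\in F$. The normalization says that counting measure is invariant. The function $\sum_yu(\cdot,y)\mu_y$ solves $-Qf=\mu$ off $o$, and hence also at $o$, since both sides sum to zero. Thus $\|\mu\|^2=\sum\mu_xu(x,y)\mu_y$. This sum does not involve $\mu_o$, so we also get positive definiteness. If $o\notin F$, the chain on $F$ is the trace of the chain on $F\cup\{o\}$, so it is balanced. It has the same norm, because the norm is determined by the numbers $d^2(x,y)=E^xL^x_{T_y}$.

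In case (T) the generator is $-U^{-1}$, where $U$ is the restriction of $u$ to $F\times F$. The killing rates form the column vector $k=U^{-1}\mathbf 1\ge0$. By the strong Markov property at the hitting time of $F$, for each $z\in S$ the row vector $(u(z,y))_{y\in F}\,U^{-1}$ is nonnegative. Integrating against $\pi_n$ and letting $n\to\infty$ shows that $\nu:=\mathbf 1^*U^{-1}\ge0$. Therefore the symmetric part of $U^{-1}$ is diagonally dominant, which gives positive definiteness.

Let $m=\sum k_x=\sum\nu_x>0$, and restart the chain with law $\nu/m$ each time it is killed. (Do the same at time zero if $X$ never hits $F$.) The new generator $Q=-U^{-1}+k\nu/m$ has zero column sums, so it has no transient states. Every state leads to the support of $\nu$, so it is irreducible. Finally, $-QU\mu=\mu$ for every charge $\mu$.
\end{proof}

\begin{lemma}\label{lem-basic}
If the charge $\mu$ has integer entries, then
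\begin{equation}\label{osc}
\max f_\mu-\min f_\mu\le\|\mu\|^2 .
\end{equation}
For all states $x,y,z,z'$,
\begin{equation}\label{lip}
|f_{xy}(z)-f_{xy}(z')|\le d^2(x,y)\wedge d^2(z,z').
\end{equation}
If $d(x,y)\le1$, then for any initial law and all $p,T<\infty$,
\begin{equation}\label{two}
\Big\|\sup_{t\le\tau_x(T)}|\ell^x_t-\ell^y_t|\Big\|_p\le C_{p,T}\,d(x,y).
\end{equation}
\end{lemma}

\begin{proof}
Let $f=f_\mu$, $\min f<s<\max f$ and $A=\{f>s\}$. Since the chain is balanced and irreducible,
\[
\mu(1_A)=\sum_{x\notin A,\,y\in A}q_{xy}(f(y)-s)+\sum_{x\in A,\,y\notin A}q_{xy}(s-f(y))>0 .
\]
Being an integer, $\mu(1_A)\ge1$. Integrating in $s$ gives (\ref{osc}).

If $\hat f$ denotes potentials for the dual, then $\nu(f_\mu)=\mu(\hat f_\nu)$ for all charges $\mu,\nu$. In particular the dual has the same norm. We get (\ref{lip}) by applying (\ref{osc}) to both chains.

Write $d=d(x,y)$. By (\ref{hit}), $\ell^y_{\tau_x(0)}$ is dominated by an exponential variable of mean $d^2$, and $s\mapsto\ell^y_{\tau_x(s)}-\ell^y_{\tau_x(0)}$ is compound Poisson with rate $d^{-2}$ and exponential jumps of mean $d^2$. Its mean is $s$, and its $j$-th cumulant is $s\,j!\,d^{2j-2}\le s\,j!\,d^j$ for $j\ge2$. Doob's inequality and the monotonicity of $\ell^y$ give (\ref{two}).
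\end{proof}

\section{Proof of Theorem \ref{theo-coup}}\label{sec-coup}

Multiplying all the local times by a constant, we may assume that $\diam_dK=1$. In Sections \ref{sec-coup}--\ref{sec-emb}, $Y$ is a balanced chain with $d\le1$ that satisfies (\ref{pack}) for $0<r\le R\le1$. Constants may depend on $C_0$, $\alpha$ and $\gamma$, but on no other feature of the chain. The next lemma is proved in Section \ref{sec-emb}.

\begin{lemma}\label{lem-coup}
For each integer $p_0$ there is a coupling of $Y$ and $W$ such that for all integers $2\le p\le p_0$, all $T\ge1$ and all $x\ne y$,
\begin{equation}\label{3.1}
E\sup_{t:\,\ell^x_t\le T}\big|\ell^x_t-\ell^y_t-W_{\ell^x_t}(\delta_x-\delta_y)\big|^p\le C_{p,T}\,d(x,y)^{p\beta_0-2}.
\end{equation}
The constant $C_{p,T}$ does not depend on $p_0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theo-coup}]
Let $D$ be a countable dense subset of $K$, and let $F_j\uparrow D$ be finite sets. Let $R_t(x,y)$ be the numerator in (\ref{coup}), and let $R^*(x,y)$ be its supremum over those $t$ for which $L^x_t<T$.

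Apply Lemmas \ref{lem-trace} and \ref{lem-coup} to $F_j$, with $p_0=j$. Extending by regular conditional distributions, we get couplings of $(L^x_\cdot)_{x\in D}$ and $(B_\cdot(x))_{x\in D}$, regarded as elements of the Polish space $C(\R_+)^D$. These couplings have fixed marginals, so a subsequence converges weakly. Since $R^*(x,y)$ is lower semicontinuous, the limit satisfies
\begin{equation}\label{3.2}
ER^*(x,y)^p\le C_{p,T}\,d(x,y)^{p\beta_0-2}
\end{equation}
for all $x\neq y$ in $D$, all integers $p\geq2$ and all $T\geq 1$. We realize this coupling on an extension of the probability space of $X$.

Let $t_T=\inf\{t:\sup_{x\in K}L^x_t\ge T-1\}$. By joint continuity $t_T\to\infty$ as $T\to\infty$. The covering numbers of $(K,d)$ grow polynomially. Hence, by (\ref{two}) and Kolmogorov's criterion, there is a finite random variable $C'$ such that for $x,y\in D$, $t\le t_T$ and $s,s'\le T$,
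\begin{equation}\label{3.3}
\begin{split}
|L^x_t-L^y_t|&\le C'd(x,y)^{1/2},\\
|B_s(x)-B_{s'}(y)|&\le C'\big(d(x,y)^{1/2}+|s-s'|^{1/4}\big).
\end{split}
\end{equation}

Fix $\beta<\beta_0$. Let $D_n$ be a maximal $2^{-16n}$-separated subset of $D$, so that $|D_n|\le C_02^{16\alpha n}$. Use (\ref{3.2}) with $p$ large and the Borel--Cantelli lemma. Almost surely, for all large $n$, we have $R^*(x',y')\le2^{-\beta n}$ whenever $x',y'\in D_n$ and $d(x',y')\le2^{2-n}$.

Now let $x,y\in D$ with $2^{-n-1}<d(x,y)\le2^{-n}$, and let $x',y'$ be nearest points of $D_n$. By (\ref{3.3}), $|R_t(x,y)-R_t(x',y')|=O(2^{-2n})$, uniformly in $t\le t_T$. Since $\beta<2$, this gives (\ref{coup}) on $D$. It extends to $K$ by continuity.
\end{proof}

We now show that (\ref{coup}) fails for every coupling if $\beta>3/2$ and $X$ starts at an accumulation point $x$ of $K$. Suppose that it holds. Let $y\to x$, and write $d=d(x,y)$ and $b_s=B_s(y)-B_s(x)$. Choose $s>0$ so that $t=\tau_x(s)$ is finite with probability greater than $3/4$. On this event, (\ref{coup}) for the pairs $(x,y)$ and $(y,x)$ gives
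\[
L^y_t=s+b_s+O(d^\beta),\qquad b_{L^y_t}=b_s+O(d^\beta).
\]
The process $b/(\sqrt2d)$ is a standard Brownian motion, so it is H\"older continuous of order $1/3$. Consequently $d^{-3/2}(b_{s+b_s}-b_s)\to0$ in probability on $\{t<\infty,\,b_s>0\}$, an event of probability greater than $1/4$. This is impossible, because given $b_s>0$ this variable has an atomless law that does not depend on $y$.

\section{Estimates for the potentials of a balanced chain}\label{sec-est}

The excursions of $Y$ from $x$, indexed by $\ell^x$, form a Poisson process. Counting measure is invariant. Therefore, per unit of $\ell^x$, the mean time spent at any state is $1$, and the mean number of jumps along $e$ is $q_e$.

\begin{lemma}\label{lem-cap}
For $0<r\le1$, the rate of excursions from $x$ that reach $\{z:d(x,z)>r\}$ is at most $Cr^{-2-\gamma}$.
\end{lemma}

\begin{proof}
This set is covered by the annuli $\{z:R/2<d(x,z)\le R\}$ with $R=2^{-j}>r$. A maximal $R/4$-separated subset of one annulus has at most $CR^{-\gamma}$ points. Each $z$ in the annulus is within $R/4$ of one of these points, say $y$. By (\ref{hit}) and (\ref{lip}),
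\[
P^z(T_y<T_x)\ge1-d^2(z,y)/d^2(x,y)\ge3/4 .
\]
Excursions that hit $y$ have rate $d^{-2}(x,y)\le4R^{-2}$. By the strong Markov property, those that hit the annulus have rate at most $CR^{-2-\gamma}$. Now sum over $R$.
\end{proof}

The next lemma says that the energy of $f_{xy}$ is carried by edges close to $x$.

\begin{lemma}\label{lem-energy}
For all $x\ne y$,
\begin{equation}\label{energy}
\sum_eq_e(\nabla_ef_{xy})^2\big(d(x,e^-)\vee d(x,e^+)\big)\le Cd(x,y)^{2\beta_0}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d=d(x,y)$ and $f=f_{xy}(x)-f_{xy}$. Then $f(x)=0$, $f(y)=d^2$, and $0\le f\le d^2$ by (\ref{osc}). We have
\[
\sum_{z'}q_{zz'}(f(z')-f(z))^2=Q(f^2)(z)+2d^2\,1_{\{z=y\}} .
\]
So, starting from any $z$, the expected sum of the squared jumps of $f(Y)$ up to time $T_x$ is $2d^2E^z\ell^y_{T_x}-f^2(z)\le2d^4$.

Let $\mathcal E(r)$ be the sum of $q_e(\nabla_ef)^2$ over the edges that have an endpoint at distance more than $r$ from $x$. This is the mean sum of squared jumps along such edges, per unit of $\ell^x$. Only the excursions in Lemma \ref{lem-cap} contribute. In each of them the first such jump contributes at most $d^4$, and the later jumps contribute at most $2d^4$ on average. Hence, using (\ref{norm}) as well,
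\[
\mathcal E(r)\le2d^2\wedge Cd^4r^{-2-\gamma}.
\]
The left-hand side of (\ref{energy}) equals $\int_0^1\mathcal E(r)\,dr$. Split this integral at $r=d^{2/(2+\gamma)}$.
\end{proof}

For a symmetric chain $\nu(f_\mu)$ is an inner product. The following factorization takes the place of this fact.

\begin{lemma}\label{lem-fact}
There are vectors $a_z$ and $b_{xy}$ in a Euclidean space such that, for all edges $e$ and all states $x,y,z,z'$,
\begin{gather}
\nabla_ef_{xy}=\langle a_{e^+}-a_{e^-},\,b_{xy}\rangle,\label{fact1}\\
|a_z-a_{z'}|^2\le Cd(z,z'),\qquad|b_{xy}|\le Cd(x,y)^{\beta_0}.\label{fact2}
\end{gather}
\end{lemma}

\begin{proof}
Let $F_0\subseteq F_1\subseteq\cdots$, where $F_n$ is a maximal $2^{-n}$-separated subset of $F$. Set
\[
k_n=4^n\sum_{j\ge0}2^{-(\alpha+1)j}\,1_{F_{n+j}} .
\]
Then $k_n\le k_{n+1}\le2^{\alpha+3}k_n$, and by (\ref{pack})
\begin{equation}\label{4.4}
\sum_{z:\,d(x,z)\le2^{-n}}k_n(z)\le2C_02^{(2+\gamma)n}.
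\end{equation}
Let $U_n=(k_n-Q)^{-1}$, with entries $u_n(x,y)$. This is the Green function of $Y$ killed at rate $k_n$. We have
\begin{equation}\label{4.5}
\begin{gathered}
\sum_zk_n(z)u_n(z,x)=1,\qquad 0\le u_n(x,x)-u_n(y,x)\le d^2(x,y),\\
u_n(z,y)\,u_n(x,x)\ge u_n(z,x)\,u_n(x,y).
\end{gathered}
\end{equation}
The first relation holds because $Y$ is balanced. The others follow from the strong Markov property and (\ref{hit}). By duality they all hold for the transpose of $u_n$ too.

We claim that
\begin{equation}\label{4.6}
c\,2^{-(2+\gamma)n}\le u_n(x,x)\le2\cdot4^{-n}.
\end{equation}
For the upper bound take $z\in F_n$ with $d(x,z)\le2^{-n}$. By (\ref{4.5}), $u_n(z,x)\le1/k_n(z)\le4^{-n}$ and $u_n(x,x)\le u_n(z,x)+4^{-n}$. For the lower bound note that $1/u_n(x,x)$ is the rate of killing per unit of $\ell^x$. It is at most the rate in Lemma \ref{lem-cap}, with $r=2^{-n}$, plus the left-hand side of (\ref{4.4}).

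Write $d=d(x,y)$. By (\ref{4.5}) and its transpose,
\[
u_n(z,x)-u_n(z,y)\le u_n(z,x)\Big(1\wedge\frac{d^2}{u_n(x,x)}\Big),\qquad\sum_zk_n(z)u_n^2(z,x)\le u_n(x,x).
\]
Hence $\sum_zk_n(z)(u_n(z,x)-u_n(z,y))_+^2$ is at most the smaller of $u_n(x,x)$ and $d^4/u_n(x,x)$, and so it is also at most $d^2$. Interchanging $x$ and $y$ and using (\ref{4.6}), we obtain
\begin{equation}\label{4.7}
\sum_zk_n(z)\big(u_n(z,x)-u_n(z,y)\big)^2\le C\min\big(4^{-n},\,d^2,\,2^{(2+\gamma)n}d^4\big).
\end{equation}
The same bound holds for the transpose of $u_n$.

Normalize $f_{xy}(y)=0$, so that $|f_{xy}|\le d^2$, and let $j_n=k_{n+1}-k_n$. Since $U_n\to0$, the resolvent equation gives
\begin{equation}\label{4.8}
f_{xy}=U_0k_0f_{xy}+\sum_{n\ge0}U_n\,j_n\,U_{n+1}(\delta_x-\delta_y).
\end{equation}
In a direct sum of copies of $\R^F$ define
\begin{align*}
a_z&=\Big(\sqrt{k_0}\,u_0(z,\cdot)\,;\ 2^{n/2}\sqrt{j_n}\,u_n(z,\cdot),\ n\ge0\Big),\\
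b_{xy}&=\Big(\sqrt{k_0}\,f_{xy}\,;\ 2^{-n/2}\sqrt{j_n}\,\big(u_{n+1}(\cdot,x)-u_{n+1}(\cdot,y)\big),\ n\ge0\Big).
\end{align*}
Recall that $j_n\le k_{n+1}\le Ck_n$. Thus $|a_z|^2\le C\sum2^nu_n(z,z)<\infty$. By (\ref{4.7}), and (\ref{4.4}) with $n=0$,
\begin{align*}
|a_z-a_{z'}|^2&\le C\sum_n2^n\big(4^{-n}\wedge d^2(z,z')\big)\le Cd(z,z'),\\
|b_{xy}|^2&\le Cd^4+C\sum_n2^{-n}\big(d^2\wedge2^{(2+\gamma)n}d^4\big)\le Cd^{2\beta_0}.
\end{align*}
In the last sum we split at $2^{-n}=d^{2/(2+\gamma)}$. Equation (\ref{4.8}) says that $f_{xy}(z)=\langle a_z,b_{xy}\rangle$. Finally, these finitely many vectors span a finite dimensional space.
\end{proof}

\section{Proof of Lemma \ref{lem-coup}}\label{sec-emb}

We first show how to cancel the jumps of a vector valued martingale. Let $v_e\in\R^m$ be given for each edge. Let $\varphi$ be a positive probability density on $\R^m$ with exponential decay, such that all derivatives of $\log\varphi$ of positive order are bounded. Set
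\begin{equation}\label{ce}
c_e(\zeta)=\frac2{\varphi(\zeta)}\int_0^1(1-r)\,\varphi(\zeta-rv_e)\,dr .
\end{equation}

\begin{lemma}\label{lem-emb}
There is a filtered probability space with independent Brownian motions $\omega_e$ and adapted right continuous processes $Y$ and $Z$ with the following properties. The process $Y$ has the law of the given chain. For every finite stopping time $\tau$ of the natural filtration of $Y$, the vector $Z_\tau$ has density $\varphi$. For all $t$,
\begin{equation}\label{emb}
\sum_ev_e\big(n_e(t)-q_e\ell^{e^-}_t\big)+Z_t-Z_0=\sum_ev_e\sqrt{q_e}\int_0^t1_{\{Y_r=e^-\}}\sqrt{c_e(Z_r)}\,d\omega_e(r).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_0$ have density $\varphi$ and be independent of $Y_0$. While $Y=x$, let
\[
dZ_t=\sum_{e:\,e^-=x}v_e\Big(q_e\,dt+\sqrt{q_ec_e(Z_t)}\,d\omega_e(t)\Big).
\]
For each $e$ with $e^-=x$, let $(Y,Z)$ jump from $(x,\zeta)$ to $(e^+,\zeta-v_e)$ at rate $q_er_e(\zeta)$, where $r_e(\zeta)=\varphi(\zeta-v_e)/\varphi(\zeta)$. The functions $r_e$ and $\sqrt{c_e}$ are bounded, and so are all their derivatives. The process is therefore well defined, and (\ref{emb}) holds by construction.

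Let $P_t$ be the semigroup of $Z$ when $Y=x$, killed at the first jump. Its generator is
\[
\mathcal Lf=\sum_{e:\,e^-=x}q_e\big(\partial_{v_e}f+\tfrac12c_e\partial^2_{v_e}f-r_ef\big).
\]
By Taylor's formula,
\[
\tfrac12\partial^2_{v_e}(c_e\varphi)=\varphi(\cdot-v_e)-\varphi+\partial_{v_e}\varphi .
\]
Hence $\mathcal L^*\varphi=-q_x\varphi$, where $q_x=-q_{xx}$. Let $f\in C_c^\infty$. Since the coefficients are smooth, $P_tf$ has bounded derivatives, locally uniformly in $t$, and satisfies $\partial_tP_tf=\mathcal LP_tf$. Integrating by parts we get
\[
\int\varphi\,P_tf=\exp(-q_xt)\int\varphi f.
\]

Thus the probability that there is no jump before time $t$ and $Z_t\in d\zeta$ is $\exp(-q_xt)\varphi(\zeta)\,d\zeta$. The probability that the first jump occurs in $dt$, is along $e$, and takes $Z$ into $d\zeta$ is
\[
\exp(-q_xt)\,q_e\,r_e(\zeta+v_e)\varphi(\zeta+v_e)\,dt\,d\zeta=\exp(-q_xt)\,q_e\,\varphi(\zeta)\,dt\,d\zeta .
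\]
By induction on the number of jumps, $Y$ has the required law, and $Z_t$ has conditional density $\varphi$ given $\{Y_r,\,r\le t\}$. The statement about $Z_\tau$ follows when $\tau$ takes countably many values, and then in general by right continuity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-coup}]
Take $v_e=a_{e^+}-a_{e^-}$ from Lemma \ref{lem-fact}, so that $|v_e|\le C$. We choose $\varphi$ so that, if $Z$ has density $\varphi$, then for all $e,x,y$ and all integers $p\le4p_0$,
\begin{equation}\label{5.3}
\|\langle b_{xy},Z\rangle\|_p\le C_p|b_{xy}|,\qquad\|c_e(Z)-1\|_p\le C_p|v_e| .
\end{equation}
These bounds hold for the standard normal density, because in that case $\varphi(\zeta-v)/\varphi(\zeta)=\exp(\langle v,\zeta\rangle-|v|^2/2)$. To satisfy the hypotheses of Lemma \ref{lem-emb} we take $\varphi$ proportional to $\exp(-H_\epsilon)$, where
\[
H_\epsilon(\zeta)=\epsilon^{-2}\big(\sqrt{1+\epsilon^2|\zeta|^2}-1\big).
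\]
As $\epsilon\downarrow0$ we have $H_\epsilon\uparrow|\zeta|^2/2$, and $|\nabla H_\epsilon|\le|\zeta|$. By dominated convergence, the finitely many bounds in (\ref{5.3}) hold for small $\epsilon$ with twice the Gaussian constants.

Apply Lemma \ref{lem-emb}. The continuous martingales $\int_0^t1_{\{Y_r=e^-\}}d\omega_e(r)$ are orthogonal, and their brackets $\ell^{e^-}_t$ tend to infinity. By Knight's theorem, \cite[Theorem V.1.9]{RY}, they equal $\xi_e(\ell^{e^-}_t)$ for independent Brownian motions $\xi_e$. Define $W$ by (\ref{W}).

Fix $x\ne y$ and $s\le T+1$. Write $d=d(x,y)$, $f=f_{xy}$, $\mu=\delta_x-\delta_y$ and $\tau=\tau_x(s)$. Take the inner product of (\ref{emb}) with $b_{xy}$, and use (\ref{fact1}) and (\ref{mart}). This gives
\begin{equation}\label{5.4}
\mu(\ell_\tau)-W_s(\mu)=f(Y_0)-f(Y_\tau)+\langle b_{xy},Z_0-Z_\tau\rangle+I_1+I_2,
\end{equation}
where
\begin{align*}
I_1&=\sum_e\sqrt{q_e}\,\nabla_ef\int_0^\tau1_{\{Y_r=e^-\}}\big(\sqrt{c_e(Z_r)}-1\big)\,d\omega_e(r),\\
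I_2&=\sum_e\sqrt{q_e}\,\nabla_ef\int_0^\infty1_{\{Y_r=e^-\}}\big(1_{\{r\le\tau\}}-1_{\{r\le\tau_{e^-}(s)\}}\big)\,d\omega_e(r).
\end{align*}
By (\ref{osc}), $|f(Y_0)-f(Y_\tau)|\le d^2$. By (\ref{5.3}) and (\ref{fact2}), the inner product in (\ref{5.4}) has $L^p$ norm at most $C_pd^{\beta_0}$.

The bracket of $I_1$ is at most $\sum_eq_e(\nabla_ef)^2J_e$, where, with $z=e^-$,
\[
J_e=\int_0^\infty\big(c_e(Z_{\tau_z(r)})-1\big)^2\,1_{\{r<\ell^z_\tau\}}\,dr .
\]
By the Minkowski and Cauchy--Schwarz inequalities, (\ref{5.3}), (\ref{two}) and (\ref{fact2}),
\[
\|J_e\|_p\le C_p|v_e|^2\int_0^\infty P(\ell^z_\tau>r)^{1/(2p)}\,dr\le C_{p,T}\,d(e^-,e^+).
\]
The bracket of $I_2$ is $\sum_eq_e(\nabla_ef)^2|\ell^{e^-}_\tau-s|$, and $\|\ell^{e^-}_\tau-s\|_p\le C_{p,T}\,d(x,e^-)$ by (\ref{two}). By Lemma \ref{lem-energy}, both brackets have $L^p$ norm at most $C_{p,T}d^{2\beta_0}$. The Burkholder--Davis--Gundy inequality now gives
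\begin{equation}\label{5.5}
\|\mu(\ell_{\tau_x(s)})-W_s(\mu)\|_p\le C_{p,T}\,d^{\beta_0}.
\end{equation}

Let $s_i=id^2$ for $0\le i\le\lceil T/d^2\rceil$, and let $R_i$ be the variable in (\ref{5.5}) with $s=s_i$. If $s_i<\ell^x_t\le s_{i+1}$, then $\ell^y_t$ lies between its values at $\tau_x(s_i)$ and $\tau_x(s_{i+1})$. Hence
\[
|\mu(\ell_t)-W_{\ell^x_t}(\mu)|\le|R_i|+|R_{i+1}|+d^2+\sup_{s,s'\in[s_i,s_{i+1}]}|W_s(\mu)-W_{s'}(\mu)| .
\]
The last term has $L^p$ norm at most $C_pd^2$. If $\ell^x_t=0$, the left-hand side is at most $|R_0|$. Summing the $p$-th moments over $i$ gives (\ref{3.1}).
\end{proof}

\section{Proof of Theorem \ref{theo-mod}}\label{sec-mod}

This section and the next do not use (\ref{pack}) or Sections \ref{sec-coup}--\ref{sec-emb}. The next lemma is proved in Section \ref{sec-max}.

\begin{lemma}\label{lem-max}
Let $Y$ be any balanced chain. Let $\M$ be a finite set of charges with integer entries, with $0\in\M$. Set
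\[
g=E\max_{\mu\in\M}W_{1/2}(\mu),\qquad\Delta=\max_{\mu\in\M}\|\mu\| .
\]
Let $T,\theta>0$. Outside an event of probability at most
\begin{equation}\label{6.1}
C\theta^{-1}\big(T^{1/2}\Delta+T^{1/4}g^{3/2}+g^2\big),
\end{equation}
where $C$ is universal, we have for all $t$ such that $\max_x\ell^x_t\le T$,
\begin{equation}\label{6.2}
\Big(\sqrt{2T}-\sqrt{2(T-\min_x\ell^x_t)}\Big)g-\theta<\max_{\mu\in\M}\mu(\ell_t)<\sqrt{2T}\,g+\theta .
\end{equation}
\end{lemma}

Note that $\Delta\le\sqrt{2\pi}\,g$. By Lemma \ref{lem-trace}, Lemma \ref{lem-max} applies to the local times of $X$ on any finite set, with $g=E\max\mu(G)$.

We first record the continuity statement used in the Introduction. Under slightly different hypotheses it is proved in \cite{EK1,perm}.

\begin{lemma}\label{lem-cont}
The local times of $X$ have a jointly continuous version.
\end{lemma}

\begin{proof}
Let $D$ be a countable dense subset of a compact set, and let $x_0\in D$. For finite $F\subseteq D$ containing $x_0$, apply Lemma \ref{lem-max} to the charges $\delta_x-\delta_y$ with $x,y\in F$ and $\rho(x,y)<\delta$. Here $g\le g_\delta$, where $g_\delta$ is the corresponding expected supremum over $D$. Since $G$ is continuous, $g_\infty<\infty$ and $g_\delta\to0$ as $\delta\to0$.

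First take $\delta=\infty$, $\theta=T/4$ and $T$ large. Outside the exceptional event, $L^{x_0}\ge T/2$ when $\max_FL$ reaches $T$. Letting $F\uparrow D$ gives
\[
P\big(\sup_{x\in D}L^x_t>T\big)\le P(L^{x_0}_t\ge T/2)+O(T^{-1/2}).
\]
So $L_t$ is bounded on $D$. Next fix $T$ and $\theta$, let $F\uparrow D$, and then let $\delta\to0$. We see that, almost surely, $L^x_t$ is uniformly continuous in $x\in D$, uniformly for bounded $t$. By (\ref{two}), the continuous extension is a version of the local time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-mod}]
Fix a relatively compact open set $V$. For a continuous function $f$ on $S$ let
\[
N_\delta(f)=\sup_{x,y\in V,\ \rho(x,y)<\delta}w(x,y)|f(x)-f(y)|,\qquad N^V(f)=\lim_{\delta\downarrow0}N_\delta(f).
\]
The graph of $w$ is separable, so the supremum can be taken over a countable set of pairs that does not depend on $f$. Let $\Delta_\delta$ be the supremum of $wd$ over the pairs in the definition of $N_\delta$. By compactness $\Delta_\delta\to0$.

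Set $\kappa(V)=\lim_{\delta\downarrow0}EN_\delta(G)$. The variance of a maximum of jointly Gaussian variables is at most the largest of their variances. It follows that $N^V(G)=\kappa(V)$ almost surely, whether or not $\kappa(V)$ is finite.

Fix $T>0$ and set $c_t=\sqrt{2T}-\sqrt{2(T-\inf_VL_t)}$. We claim that, almost surely, for all $t$ with $\sup_VL_t\le T$,
\begin{equation}\label{6.3}
c_t\,\kappa(V)\le N^V(L_t)\le\sqrt{2T}\,\kappa(V),
\end{equation}
where $0\cdot\infty=0$. In the proof of (\ref{6.3}), $t$ ranges over such times, and probabilities are outer probabilities.

Replacing $w$ by $n\lfloor w/n\rfloor$ changes $w$ by at most $n$. By uniform continuity this changes neither $N^V(f)$ nor $\kappa(V)$, and it does not increase $\Delta_\delta$. So for any $n$ we may assume that $w/n$ is integer valued.

Let $J$ be a finite set of pairs in $V$ with $\rho(x,y)<\delta$. Let $N_J$ be the maximum over $J$, and let $g_J=EN_J(G)$. Apply Lemma \ref{lem-max} to $0$ and the charges $\pm n^{-1}w(x,y)(\delta_x-\delta_y)$, $(x,y)\in J$, with $\theta/n$ in place of $\theta$. We get
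\begin{equation}\label{6.4}
c_t\,g_J-\theta<N_J(L_t)<\sqrt{2T}\,g_J+\theta\qquad\text{for all }t,
\end{equation}
outside an event of probability at most
\begin{equation}\label{6.5}
C\theta^{-1}\big(T^{1/2}\Delta_\delta+T^{1/4}g_J^{3/2}n^{-1/2}+g_J^2n^{-1}\big).
\end{equation}

For the upper bound in (\ref{6.3}) we may assume that $\kappa(V)<\infty$. Let $J$ increase to the countable set of pairs, and then let $\delta\to0$. The probability that $N^V(L_t)>\sqrt{2T}\kappa(V)+2\theta$ for some $t$ is seen to be $O(n^{-1/2})$. This event does not depend on $n$, so it is null.

For the lower bound let $0<k<\kappa(V)$. Adding one pair to $J$ raises $g_J$ by at most $\Delta_\delta$. Hence for each small $\delta$ we can choose $J$ with $k\le g_J\le k+\Delta_\delta$. The probability that $N_\delta(L_t)<c_tk-\theta$ for some $t$ is then at most (\ref{6.5}). As $\delta\downarrow0$ these events increase to the event that $N^V(L_t)<c_tk-\theta$ for some $t$. Its probability is therefore $O(n^{-1/2})$, and so it too is null. This proves (\ref{6.3}).

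Now use (\ref{6.3}) for all rational $T$ and all $V$ in a countable base. For every continuous $f$,
\[
\limsup_{x,y\to z}\,w(x,y)|f(x)-f(y)|=\inf_{V\ni z}N^V(f).
\]
This gives (\ref{kappa}) with $\kappa(z)=\inf_{V\ni z}\kappa(V)$. Given $z$ and $t$, let $V$ shrink to $z$ and let $T\downarrow L^z_t$, keeping $T\geq\sup_VL_t$. Both $c_t$ and $\sqrt{2T}$ tend to $(2L^z_t)^{1/2}$, and we get (\ref{mod}).
\end{proof}

\section{Proof of Lemma \ref{lem-max}}\label{sec-max}

All constants in this section are universal. We may assume that $g>0$. Call $a\in\R^\M$ {\it admissible} if $|a_\mu-a_\nu|\le\|\mu-\nu\|^2$ for all $\mu,\nu\in\M$. The jumps of the martingale $M_t=(M_t(\mu))_{\mu\in\M}$ are the vectors $a^{xy}=(f_\mu(y)-f_\mu(x))_{\mu\in\M}$. By (\ref{osc}) they are admissible. This is where we need integer entries.

\begin{lemma}\label{lem-soft}
For $0<\epsilon\le1$ there is a smooth convex function $\Phi$ on $\R^\M$, with bounded derivatives of every positive order, such that for all $\zeta\in\R^\M$ and all admissible $a$,
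\begin{equation}\label{7.1}
0\le\Phi(\zeta)-\max_\mu\zeta_\mu\le Cg^2/\epsilon,\qquad|\partial_a^3\Phi(\zeta)|\le\epsilon\,\partial_a^2\Phi(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
We use the majorizing measure theorem, \cite[Theorem 2.4.1]{Tal}. It gives an increasing sequence of partitions $\mathcal A_n$ of $\M$, with $|\mathcal A_0|=1$ and $|\mathcal A_n|\le2^{2^n}$, such that for every $\mu$
\begin{equation}\label{7.2}
\sum_{n\ge0}2^{n/2}\diam A_n(\mu)\le\Gamma:=Cg .
\end{equation}
Here $A_n(\mu)$ is the cell of $\mathcal A_n$ that contains $\mu$, and diameters are taken for $\|\cdot\|$. For large $n$ all cells are singletons.

We define a function $\Phi_A$ for each $A\in\mathcal A_n$, by backward induction on $n$. If $A=\{\mu\}$, let $\Phi_A(\zeta)=\zeta_\mu$. Otherwise let
\[
\Phi_A=\frac1\lambda\log\sum_{A'}\exp(\lambda\Phi_{A'}),\qquad\lambda=\frac{\epsilon\,2^{n/2}}{3\Gamma\diam A},
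\]
where the sum is over the cells $A'\in\mathcal A_{n+1}$ contained in $A$. Let $\Phi$ be the function at level $0$. It is smooth and convex, with bounded derivatives. Also
\[
0\le\Phi_A-\max_{A'}\Phi_{A'}\le2^{n+1}/\lambda=6\Gamma\epsilon^{-1}2^{n/2}\diam A.
\]
Together with (\ref{7.2}) this gives the first part of (\ref{7.1}).

Let dots denote derivatives in the direction $a$. Let $p_{A'}=\exp(\lambda(\Phi_{A'}-\Phi_A))$, which are probabilities, and let $m_{A'}=\dot\Phi_{A'}-\dot\Phi_A$. Differentiating, we get $\dot\Phi_A=\sum p_{A'}\dot\Phi_{A'}$ and
\begin{align*}
\ddot\Phi_A&=\lambda\sum p_{A'}m_{A'}^2+\sum p_{A'}\ddot\Phi_{A'},\\
\dddot\Phi_A&=\lambda^2\sum p_{A'}m_{A'}^3+3\lambda\sum p_{A'}m_{A'}\ddot\Phi_{A'}+\sum p_{A'}\dddot\Phi_{A'} .
\end{align*}
Both $\dot\Phi_A$ and $\dot\Phi_{A'}$ are averages of the numbers $a_\mu$, $\mu\in A$. Hence $|m_{A'}|\le(\diam A)^2$. So if $|\dddot\Phi_{A'}|\le k\ddot\Phi_{A'}$ for all $A'$, then
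\[
|\dddot\Phi_A|\le\big(k+3\lambda(\diam A)^2\big)\ddot\Phi_A=\big(k+\epsilon\Gamma^{-1}2^{n/2}\diam A\big)\ddot\Phi_A .
\]
The second part of (\ref{7.1}) follows by induction and (\ref{7.2}).
\end{proof}

The next lemma says that if we supply Gaussian noise for the local time that is missing at each state, we recover the Gaussian process, as far as maxima are concerned.

\begin{lemma}\label{lem-comp}
Let $\tau$ be a stopping time with $\max_x\ell^x_\tau\le T$, and let $W$ be independent of $Y$. For every $b\in\R^\M$,
\begin{equation}\label{7.3}
\Big|E\max_\mu\big(b_\mu+\mu(\ell_\tau)+W_{T-\ell_\tau}(\mu)\big)-E\max_\mu\big(b_\mu+W_T(\mu)\big)\Big|\le\mathcal R,
\end{equation}
where $\mathcal R=C(T^{1/4}g^{3/2}+g^2)$.
\end{lemma}

\begin{proof}
Let $\Psi_\pm(\zeta,v)=E\Phi(\zeta+e^{\pm\epsilon/2}W_v)$. By (\ref{W}),
\begin{equation}\label{7.4}
\frac{\partial\Psi_\pm}{\partial v_x}=\frac{e^{\pm\epsilon}}2\sum_{y\ne x}q_{xy}\,\partial^2_{a^{xy}}\Psi_\pm .
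\end{equation}
Let $a$ be admissible. By (\ref{7.1}), $\partial_a^2\Phi$ varies by at most a factor $e^\epsilon$ along the segment from $\zeta$ to $\zeta+a$. Therefore
\begin{equation}\label{7.5}
\frac{e^{-\epsilon}}2\partial_a^2\Phi(\zeta)\le\Phi(\zeta+a)-\Phi(\zeta)-\partial_a\Phi(\zeta)\le\frac{e^\epsilon}2\partial_a^2\Phi(\zeta).
\end{equation}
Averaging, we see that (\ref{7.5}) also holds for $\Psi_\pm(\cdot,v)$.

By (\ref{mart}) and (\ref{7.4}), when $Y_t=x$ the process $\Psi_\pm(b+M_t,T-\ell_t)$ has drift
\[
\sum_{y\ne x}q_{xy}\Big(\Psi_\pm(\cdot+a^{xy},\cdot)-\Psi_\pm-\partial_{a^{xy}}\Psi_\pm-\frac{e^{\pm\epsilon}}2\partial^2_{a^{xy}}\Psi_\pm\Big)(b+M_t,T-\ell_t).
\]
By (\ref{7.5}) this is nonpositive for $\Psi_+$ and nonnegative for $\Psi_-$. Since $\tau\le|F|T$, optional stopping gives
\begin{equation}\label{7.6}
E\Psi_+(b+M_\tau,T-\ell_\tau)\le\Psi_+(b,T),\qquad E\Psi_-(b+M_\tau,T-\ell_\tau)\ge\Psi_-(b,T).
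\end{equation}

If $\max_xv_x\le s$, then $W_s-W_v$ is centered and independent of $W_v$. By Jensen's inequality,
\begin{equation}\label{7.7}
E\max_\mu W_v(\mu)\le\sqrt{2s}\,g .
\end{equation}
Since $0\in\M$, we also have $E\max_\mu|W_v(\mu)|\le2\sqrt{2s}\,g$. Hence, when $\max_xv_x\le T$,
\[
\Big|\Psi_\pm(\zeta,v)-E\max_\mu\big(\zeta_\mu+W_v(\mu)\big)\Big|\le Cg^2/\epsilon+C\epsilon\sqrt T\,g .
\]
Moreover $|M_\tau(\mu)-\mu(\ell_\tau)|\le\Delta^2\le2\pi g^2$, by (\ref{osc}). Use these bounds in (\ref{7.6}), with $\epsilon=1\wedge g^{1/2}T^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-max}]
Let $\tau$ be the smaller of $\inf\{t:\max_x\ell^x_t>T\}$ and the first time at which (\ref{6.2}) fails. Set
\[
J=\max_\mu\big(\mu(\ell_\tau)+W_{T-\ell_\tau}(\mu)\big),\qquad J_0=\max_\mu W_T(\mu),\qquad m=EJ_0=\sqrt{2T}\,g .
\]
Lemma \ref{lem-comp} with $b=0$ gives $|EJ-m|\le\mathcal R$. With $b_0=m$ and all other $b_\mu=0$, it gives $E(J-m)_+\le E(J_0-m)_++\mathcal R$. The variance of $J_0$ is at most $2T\Delta^2$. Consequently
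\begin{equation}\label{7.8}
E|J-m|=2E(J-m)_+-E(J-m)\le\sqrt{2T}\,\Delta+3\mathcal R .
\end{equation}

Let $\bar J=E(J\,|\,Y)$. By Jensen's inequality and (\ref{7.7}),
\[
\max_\mu\mu(\ell_\tau)\le\bar J\le\max_\mu\mu(\ell_\tau)+\sqrt{2(T-\min_x\ell^x_\tau)}\;g .
\]
Suppose that (\ref{6.2}) fails at some $t$ with $\max_x\ell^x_t\le T$. By continuity it fails at $\tau$, and then $|\bar J-m|\ge\theta$. Since $E|\bar J-m|\le E|J-m|$, (\ref{7.8}) and Markov's inequality give (\ref{6.1}).
\end{proof}

\section{$L^p$ moduli}\label{sec-lp}

\begin{proof}[Proof of Theorem \ref{theo-lp}]
Write $D_hf(x)=(f(x+h)-f(x))/\sigma(h)$. The set $K=[a,b+1]$ satisfies (\ref{pack}) with $\gamma=\alpha=1/c$. By Theorem \ref{theo-coup}, we may replace $D_hL_t(x)$ by $D_hB_s(x)$ evaluated at $s=L^x_t$, since the difference tends to zero uniformly.

Let $q=p\vee4$, and let $|\cdot|_q$ be the norm of $L^q[a,b]$. For an interval $I=[s_0,s_1]$ set
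\[
\Xi_I=\sup_{0<h\le1}\Big|\sup_{s\in I}|D_h(B_s-B_{s_0})|\,\Big|_q .
\]
By (\ref{glp}), the seminorm $N(G)=\sup_{0<h\le1}|D_hG|_q$ is finite almost surely. By Fernique's theorem it has all moments. In L\'evy's dyadic construction of $B_s$, $s\in[0,1]$, the $j$-th generation consists of at most $2^j$ copies of $\sqrt2G$, multiplied by functions of $s$ that have disjoint supports and are bounded by $2^{-j/2}$. Hence
\[
\|\Xi_{[0,1]}\|_q\le\sqrt2\,\|N(G)\|_q\sum_{j\ge0}2^{-j/2+j/q}<\infty .
\]
By scaling, $E\,\Xi_I^q=C|I|^{q/2}$. Let $\Sigma_m$ be the sum of $\Xi_I^q$ over the dyadic intervals $I\subseteq[0,T]$ of length $2^{-m}$. Then $\sum_mE\Sigma_m<\infty$, so almost surely $\Sigma_m\to0$ for every integer $T$.

Given $t$, take $T>\sup_KL_t+1$. Divide $[a,b]$ at rational points into intervals $J$, on each of which $|L^x_t-s_J|\le2^{-m}$ for some nonnegative multiple $s_J$ of $2^{-m}$. Replacing $s=L^x_t$ by $s_J$ on each $J$ changes $D_hB_s(x)$ by at most $2\Sigma_m^{1/q}$ in $L^q[a,b]$, uniformly in $h$. By (\ref{glp}), outside a null set that does not depend on $t$,
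\[
\lim_{h\downarrow0}\sum_J\int_J|D_hB_{s_J}(x)|^p\,dx=E|\eta|^p\sum_J|J|\,(2s_J)^{p/2}.
\]
Letting $m\to\infty$ completes the proof.
\end{proof}

\end{document}
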